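\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bff}{\mathbf f}
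\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathscr L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ind}{Ind}

\title[Embedded Minimal Lagrangians of Unbounded Topology]{Embedded Minimal Lagrangians of Unbounded Topology in Complex Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every sufficiently large $n$, the space $\CP^n$ contains closed embedded minimal Lagrangian submanifolds of infinitely many homotopy types. Their volumes, first Betti numbers, and Hamiltonian indices tend to infinity. The examples are spiral products whose profile is a Lagrangian surface in $\Sph^2\times\Sph^2$ rather than a curve. The dimensions and rotation speeds of the factors enter the profile equation as parameters. For one fixed choice of these parameters, we join a real torus to arbitrarily many copies of the central torus. The copies lie at geometrically decreasing distances, and the necks sit at the critical points of a Green function. As a consequence, $\CC^{n+1}$ contains closed embedded Lagrangian self-shrinkers of unbounded entropy and topology.
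\end{abstract}

\maketitle

\section*{Introduction}

Lawson \cite{Lawson} showed that the round three-sphere contains closed embedded minimal surfaces of every genus. In K\"ahler geometry the corresponding objects are the closed embedded minimal Lagrangians of $\CP^n$. They are the Hopf projections of links of special Lagrangian cones $C$ such that each rotated cone $e^{i\theta}C$ either equals $C$ or meets it only at the vertex. This condition is very restrictive. The basic global question is whether it bounds the volume and the topology in each dimension.

We show that it bounds neither once the dimension is large. To our knowledge, no fixed $\CP^n$ was previously known to contain infinitely many diffeomorphism types of closed embedded minimal Lagrangians, or a sequence of them with unbounded volume.

Immersed examples are plentiful already in $\CP^2$ \cite{CM,HK}, and Heller--Ouyang--Pedit \cite{HOP} obtained surfaces of unbounded genus whose lifts to $\Sph^5$ are embedded. Embeddedness in projective space is a different matter. Oh \cite[p.~482]{Oh94} conjectured that $\mathbb{RP}^2$ and the Clifford torus are the only embedded examples in $\CP^2$, and Luo--Ma--Yin \cite{LMY} recently proved this for orientable surfaces. In higher dimensions the classical examples are homogeneous \cite{NT,BG}. Mironov--Panov \cite{MP} attach a Hamiltonian-minimal embedding to every Delzant polytope. Minimality, however, forces monotonicity, and monotonicity forces the polytope to be Fano \cite{Og}.

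The closest earlier work is that of Li--Zhang \cite{LZ}. They develop the global theory of the spiral product, which originates in \cite{CLU} and couples two factors through a profile curve. In spheres they obtain embedded special Legendrians of unbounded volume and index. They also find embedded Delaunay-type minimal Lagrangians in projective space, and prove that the projective quotient is embedded exactly when a reduced winding number equals one \cite[Theorem~E]{LZ}. For given factors this leaves only finitely many return orders, because the relative phase advance per cell has positive limits at both ends of the energy range \cite[Section~5.2]{LZ}.

We replace the profile curve by a surface. Let $X=\Sph^2\times\Sph^2$, with cylindrical coordinates $x\in(\RR/2\pi\ZZ)^2$, $y\in[-1,1]^2$ and symplectic form $\omega=\sum dy_i\wedge dx_i$. Put $X^\circ=\{|y_1|,|y_2|<1\}$.

\begin{definition}[Profile surface]\label{df:profile}
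A \emph{potential} is a smooth convex function $\varphi$ on $[-1,1]^2$ with $\varphi(-y)=\varphi(y)$ and $\varphi(0)=0$. Potentials carry the $C^\infty$ topology. Set
\[
 h(y)=(\artanh y_1,\artanh y_2)+\nabla\varphi(y),\qquad \zeta=x+ih(y).
\]
A Lagrangian surface $\Sigma\subset X$ is a \emph{$\varphi$-profile} if
\begin{equation}\label{eq:profile}
 d\arg\bigl(d\zeta_1\wedge d\zeta_2|_\Sigma\bigr)+y\cdot dx=0
 \qquad\text{on }\Sigma\cap X^\circ .
\end{equation}
\end{definition}

\begin{definition}[Spiral product over a surface]\label{df:product}
Fix positive even integers $d_\pm$, an integer $p>2\max d_\pm$, and an integer $d_0\geq0$. Put $\ba_\pm=d_\pm(1,\pm1)$. Consider the blocks $(p_k,\ba_k)\in\ZZ_{>0}\times\ZZ^2$ given by
\[
 (1,\pm\mathbf e_1),\quad(1,\pm\mathbf e_2),\quad(p,\pm\ba_+),\quad(p,\pm\ba_-),
 \quad\text{and $d_0$ copies of }(1,0).
\]
Let $n+1=\sum p_k=4p+4+d_0$, and let
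\[
 \mathcal Z=\bigl\{\xi\in\CC^{8+d_0}:\ |\xi_k|^2=p_k+\ba_k\cdot y\ \text{ for all $k$, for some }y\in[-1,1]^2\bigr\}.
\]
With $\theta_k=\arg\xi_k$ and $x=\sum\theta_k\ba_k$, we obtain a map $\Pi=(x,y):\mathcal Z\to X$. The factor $Y_k$ is the real sphere $\Sph^{p-1}\subset\RR^p$ if $p_k=p$, and the point $\{1\}$ otherwise. The \emph{spiral product} over $\Sigma\subset X$ is
\[
 M_\Sigma=\bigl\{(\xi_k\eta_k)_k:\ \xi\in\Pi^{-1}(\Sigma),\ \eta_k\in Y_k\bigr\}\subset\CC^{n+1},
\]
and $L_\Sigma$ is its image in $\CP^n$. The associated \emph{block potential} is defined by
\begin{equation}\label{eq:block}
 \nabla\varphi(y)=\sum_\pm\ba_\pm\artanh\frac{\ba_\pm\cdot y}{p}.
\end{equation}
It does not depend on $d_0$.
\end{definition}

\begin{thmA}[Reduction to the profile equation]
Let $\Sigma\subset X$ be a closed embedded Lagrangian surface. Then $L_\Sigma\subset\CP^n$ is a closed embedded Lagrangian which fibers over $\Sigma$ with connected fibers. It is minimal if and only if $\Sigma$ is a profile for the block potential.
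\end{thmA}

This is an explicit case of reduction by symmetry, which goes back to Hsiang--Lawson \cite{HsL} and was developed for Lagrangians by Dong \cite{Dong} and Kajigaya \cite{Kaj}. Zhang \cite{Zhang} has used higher-dimensional profiles to construct minimal submanifolds of spheres. What matters here is that the integers $p,d_\pm$ act almost as two continuous parameters in \eqref{eq:profile}. One choice of them supports infinitely many solutions.

\begin{thmB}[Embedded stacks of every height]
There exist $p,d_+,d_-$ such that, for every $N\geq1$, their block potential has a closed connected embedded profile $\Sigma_N$ with $\chi(\Sigma_N)=-8N$.
\end{thmB}

The essential point is that $p$ does not depend on $N$. This yields the main result of the paper.

\begin{thmC}[Unbounded topology, volume, and index]
There is an integer $n_0$ with the following property. For every $n\geq n_0$ there are a constant $C$ and closed connected embedded minimal Lagrangians $L_N\subset\CP^n$, $N=1,2,\dots$, such that
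\[
 b_1(L_N)\geq8N+1,\qquad C^{-1}N\leq\Vol(L_N)\leq CN,\qquad \Ind_{\mathrm{Ham}}(L_N)\geq N-C .
\]
In particular, $\CP^n$ contains closed embedded minimal Lagrangians of infinitely many homotopy types.
\end{thmC}

The same profiles give singularity models for Lagrangian mean curvature flow and for special Lagrangian submanifolds. As in \cite{LZ}, a submanifold of the sphere is \emph{phase-saturated} if each of its scalar rotations is either equal to it or disjoint from it.

\begin{thmD}[Self-shrinkers and cones]
For every $n\geq n_0$, the space $\CC^{n+1}$ contains closed connected embedded Lagrangian self-shrinkers of unbounded entropy and first Betti number. The sphere $\Sph^{2n+1}$ contains closed connected embedded phase-saturated special Legendrians of unbounded volume and first Betti number.
\end{thmD}

The proof gives no explicit value of $n_0$, and the $L_N$ are nonorientable (Remark~\ref{rm:orient}). We make no claim about low dimensions or about orientable examples in $\CP^n$.

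We now describe the mechanism behind Theorem B. Two nearby exact Lagrangian graphs cross at the critical points of the difference of their generating functions. A neck can remove a saddle, but not an extremum. We therefore use a Green function $G$ of the Jacobi operator of the torus $\{y=0\}$ with four poles of alternating signs. It has four saddles and no other critical point, and its saddles are a translate of its poles. Opening the saddles of one sheet thus creates the poles of the next sheet, and the pattern repeats. The small critical value of $G$ fixes the ratio of consecutive scales. The first sheet is attached to a transverse torus, whose Jacobi operator is tuned to be nearly resonant so that it can support the first necks.

Several tools are borrowed. The necks are the two-dimensional Lawlor necks \cite{Lawlor}, which were used to resolve double points in \cite{Lee}. Matching Green functions to necks modulo a substitute kernel follows Kapouleas \cite{Kap}. Stacks of tori in three-manifolds were constructed by Wiygul \cite{Wiygul} and by Chen--Traizet \cite{CT}, and sheets accumulating on a limit sheet appear in the work of Aryan--McWeeney \cite{AM}. The new ingredients are the self-reproducing pattern of poles and saddles, which gives embeddedness in codimension two, and its realization inside a fixed projective space.

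\section{Spiral Products and the Reduced Phase Equation}

In this section we prove Theorem A and show that block potentials approximate a two-parameter family of quadratic potentials.

\subsection{The Lagrangian angle}

Let $\KK=\{(e^{i\theta_k})_k:\sum\theta_k\ba_k\in2\pi\ZZ^2\}$. Since $\mathbf e_1$ and $\mathbf e_2$ occur among the $\ba_k$, this is a connected torus of codimension two. It contains the scalars because $\sum\ba_k=0$. It also contains the sign change of each block with $p_k=p$, because $d_\pm$ are even.

Only the first four coordinates can vanish on $\mathcal Z$. Every $\KK$-orbit meets the slice on which the other coordinates are positive. This slice is $\Sph^3(\sqrt2)\times\Sph^3(\sqrt2)$, and $\Pi$ restricts to the product of the Hopf maps. Hence $\Pi:\mathcal Z\to X$ is a principal $\KK$-bundle.

\begin{proof}[Proof of Theorem A]
The map $(\xi,\eta)\mapsto(\xi_k\eta_k)_k$ is an immersion of $\Pi^{-1}(\Sigma)\times\prod Y_k$. Its fibers are the orbits of the free action of $(\ZZ/2)^4$ by $(\xi_k,\eta_k)\mapsto(-\xi_k,-\eta_k)$. Thus $M_\Sigma$ is a closed embedded $(n+1)$-manifold. It lies in the sphere of radius $\sqrt{n+1}$ and is invariant under unit scalars. It fibers over $\Sigma$, and the fibers are orbits of the connected group $\KK\times\mathrm{SO}(p)^4$.

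The set $\Sigma\cap X^\circ$ is dense in $\Sigma$, since $X\setminus X^\circ$ is a union of four symplectic spheres. So we may compute over $X^\circ$. Let $\mathbf x$ be the position vector. The Liouville form $\lambda=\langle i\mathbf x,\cdot\,\rangle$ restricts to
\[
 \lambda=\sum|\xi_k|^2d\theta_k=\sum p_k\,d\theta_k+y\cdot dx .
\]
This form is closed, so $M_\Sigma$ is Lagrangian. The first assertion follows on dividing by the scalars.

By \eqref{eq:block} we have $h=\frac12\sum\ba_k\log(p_k+\ba_k\cdot y)$, and therefore $\sum\ba_k\log\xi_k=i\bar\zeta$. Contracting $\bigwedge_kd\log\xi_k$ with a basis of the Lie algebra of $\KK$ gives a constant multiple of $d\bar\zeta_1\wedge d\bar\zeta_2$. The Lagrangian angle of $\Pi^{-1}(\Sigma)$ is thus $\sum\theta_k-\arg(d\zeta_1\wedge d\zeta_2|_\Sigma)$, up to a locally constant function. The factor $Y_k$ adds $(p_k-1)\theta_k$. Hence the Lagrangian angle $\Theta$ of $M_\Sigma$ satisfies
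\[
 \lambda-d\Theta=d\arg(d\zeta_1\wedge d\zeta_2|_\Sigma)+y\cdot dx .
\]
The Euclidean mean-curvature vector is $\mathbf H=i\nabla\Theta$ \cite{HL}, and $i\mathbf x$ is tangent to $M_\Sigma$. So \eqref{eq:profile} is equivalent to
\begin{equation}\label{eq:shrinker}
 \mathbf H=-\mathbf x,
\end{equation}
which says that $M_\Sigma$ is minimal in the sphere. The Hopf fibers are geodesics, so this holds exactly when $L_\Sigma$ is minimal.
\end{proof}

\subsection{Factors of large dimension}

For $|\sigma|<Q$, put $\varphi_{Q,\sigma}(y)=\frac12Q|y|^2+\sigma y_1y_2$.

\begin{lemma}[Approximation by block potentials]\label{lm:approx}
Every $\varphi_{Q,\sigma}$ is a limit of block potentials.
\end{lemma}

\begin{proof}
Let $p\to\infty$ and choose even $d_\pm$ with $d_\pm^2/p\to(Q\pm\sigma)/2$. Then $d_\pm/p\to0$, and \eqref{eq:block} converges smoothly to $\sum_\pm\frac12(Q\pm\sigma)(y_1\pm y_2)(1,\pm1)=\nabla\varphi_{Q,\sigma}$.
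\end{proof}

\section{Model Profiles, Green Functions, and Tuning}

Every potential has two obvious profiles. The \emph{central torus} is $\sT=\{y=0\}$. The \emph{real torus} is $\sA=\mathfrak m\times\mathfrak m$, where $\mathfrak m\subset\Sph^2$ is the great circle formed by the meridians $x=0$ and $x=\pi$. They meet in the four points $P=(\pi\ZZ/2\pi\ZZ)^2\subset\sT$. We put $q=(\frac\pi2,\frac\pi2)\in\sT$.

\subsection{Symmetries and normalized coordinates}

Let $t$ be a local primitive of $y\cdot dx$ on a Lagrangian surface. Put $B=Dh(0)$, so that $B\geq I$. The surface is a profile wherever the two-form
\[
 \Psi=(\det B)^{-1/2}\Im\bigl(e^{it}d\zeta_1\wedge d\zeta_2\bigr)
\]
vanishes on it. This condition is invariant under the group $\Gamma\cong(\ZZ/2)^3$ generated by
\[
 \iota(x,y,t)=(-x,-y,t),\qquad \mathfrak s_i(x,y,t)=(x+\pi\mathbf e_i,-y,-t),\quad i=1,2 .
\]
A function $v$ on a $\Gamma$-invariant surface is \emph{symmetric} if $v\circ\iota=v$ and $v\circ\mathfrak s_i=-v$. The sets $P$ and $q+P$ are $\Gamma$-orbits. A symmetric function on $\sT$ is even about $0$ and about $q$. It is invariant under translation by $2q$, and its translate by $q$ is again symmetric.

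Near $x_0\in\{0,q\}$ put $x'=B^{-1/2}(x-x_0)$ and $y'=B^{1/2}y$, and define
\[
 z=x_1'+ix_2',\qquad w=y_1'-iy_2',\qquad \sH=B^{-1/2}Dh(y)B^{-1/2}.
\]
Then $y\cdot dx=\Re(w\,dz)$, and $\sH=I+O(|w|^2)$ because $h$ is odd. The stabilizer of $x_0$ in $\Gamma$ is generated by $(z,w,t)\mapsto(-z,-w,t)$. With $\varsigma=\sH\,dy'$, we have
\begin{equation}\label{eq:Psi}
 \Psi=\cos t\,(\varsigma_1\wedge dx_2'+dx_1'\wedge\varsigma_2)+\sin t\,(dx_1'\wedge dx_2'-\varsigma_1\wedge\varsigma_2).
\end{equation}
At $t=w=0$ this is $\Im(dw\wedge dz)$. We give $\sT$ the flat metric $|dz|^2$, with Laplacian $\Delta=\sum B_{il}\partial_{x_i}\partial_{x_l}$. All expansions below hold with derivatives: $O(|z|^k)$ includes the bound $C_i|z|^{k-i}$ for derivatives of order $i$.

\subsection{The central torus}

The \emph{graph} of a function $U$ on $\sT$ is given by $w=2\partial_zU$, $t=U$. On it $\Psi=\cP_\sT(U)\,dA_z$, where
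\begin{equation}\label{eq:PT}
 \cP_\sT(U)=\cos U\,\tr(\sH D^2U)+\sin U\,\bigl(1-\det\sH\det D^2U\bigr).
\end{equation}
The linearization at $0$ is $\Delta+1$. A symmetric function contains only Fourier modes $e^{ik\cdot x}$ with $k_1,k_2$ odd, and for these $k\cdot Bk\geq2$. So $\Delta+1$ is invertible on symmetric functions. Let $G$ be the symmetric solution of $(\Delta+1)G=0$ on $\sT\setminus P$ with singularity $-\log|z|$ at $0$. Since $G$ is even about $0$ and $q$,
\begin{equation}\label{eq:G}
\begin{aligned}
 G&=-\log|z|+a+O(|z|^{3/2})&&\text{near }0,\\
 G&=\delta+\tfrac12\Re(cz^2)+O(|\delta||z|^2+|z|^4)&&\text{near }q .
\end{aligned}
\end{equation}
The constants $a,\delta\in\RR$ and $c\in\CC$ depend smoothly on $B$.

\begin{lemma}[Poles and saddles]\label{lm:green}
For $\varphi_{Q,0}$ we have $\delta=0$ and $c\neq0$, and the critical set of $G$ is exactly $q+P$. Along the family $\varphi_{Q,\sigma}$ we have $\partial_\sigma\delta>0$ at $\sigma=0$.
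\end{lemma}

\begin{proof}
The calculation is carried out in Appendix~\ref{ap:green}.
\end{proof}

\subsection{The real torus}

Foliate a thin annulus around $\mathfrak m$ by transverse arcs. We choose the arcs to be parallels near $y=0$, and the foliation to be invariant under $x\mapsto-x$, $x\mapsto\pi-x$, and $y\mapsto-y$. This identifies the annulus symplectically with a neighborhood of the zero section of $T^*\mathfrak m$. The resulting primitive $\lambda_{\mathfrak m}$ of $dy\wedge dx$ equals $-x\,dy$ near the origin. The \emph{graph} of a $C^1$-small function $V$ on $\sA$ is the section on which $\lambda_{\mathfrak m}\oplus\lambda_{\mathfrak m}=dV$. Near $0\in P$ it is given by
\[
 z=-2\partial_wV,\qquad t=V+\Re(wz)=V-y\cdot\nabla V .
\]

\begin{lemma}[The equation near $\sA$]\label{lm:PA}
There is a smooth second-order operator $\cP_\sA$ whose zeros have graphs that are profiles. It preserves symmetric functions, depends continuously on $\varphi$, and satisfies $\cP_\sA(0)=0$. Near $0\in P$ we have $\Psi=\cP_\sA(V)\det\sH\,dA_w$ and
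\begin{equation}\label{eq:PA}
 \cP_\sA(V)=\cos t\,\tr(\sH^{-1}D^2V)+\sin t\,\bigl(1-\det\sH^{-1}\det D^2V\bigr).
\end{equation}
The linearization at $0$ is $\Delta_\sA+1$, where
\[
 \Delta_\sA V=\tr\bigl((Dh)^{-1}D_y^2V\bigr)-y\cdot\nabla_yV\qquad\text{on }\sA\cap X^\circ .
\]
The operator $\Delta_\sA$ is self-adjoint for a smooth positive measure $d\rho$ on $\sA$.
\end{lemma}

\begin{proof}
On the annulus with the poles removed, write $y\,dx-\lambda_{\mathfrak m}=dS$, with $S=0$ on the meridian $x=0$. Near the pole $y=\pm1$ the function $S\mp x$ is smooth, because $(y\mp1)dx$ is. It follows that $e^{iS}$ is single-valued and equals $-1$ on the meridian $x=\pi$. Near $y_i=\pm1$, the function $e^{\pm i\zeta_i}$ is a smooth positive multiple of the smooth coordinate $e^{\pm ix_i}(1-y_i^2)^{1/2}$.

Choose an even function $k>0$ on $(-1,1)$ which equals $1$ near $0$ and $(1-y^2)^{1/2}$ near $\pm1$. By the preceding observations,
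\[
 \Omega=k(y_1)k(y_2)\,e^{i(S_1+S_2)}\,d\zeta_1\wedge d\zeta_2
\]
extends smoothly to a neighborhood of $\sA$, and $\Omega|_\sA$ is a real area form. Define $\cP_\sA(V)$ to be the pullback of $\Im(e^{iV}\Omega)$ by the graph of $V$, divided by $\Omega|_\sA$. Since $V+S_1+S_2$ is a primitive of $y\cdot dx$ on the graph, the zeros of $\cP_\sA$ give profiles. The symmetry follows from $\iota^*\Omega=\Omega$ and $\mathfrak s_i^*\Omega=-\bar\Omega$, and \eqref{eq:PA} follows from \eqref{eq:Psi}.

Since $\sA$ is a solution, the linearization does not depend on the transverse foliation. On $\sA\cap X^\circ$ it can therefore be computed with the parallels, which gives the stated formula.

Write $h=\nabla\Phi$. The cofactor matrix of a Hessian is divergence free, so $\Delta_\sA$ has divergence form with respect to $d\rho=\det Dh\;e^{\Phi-y\cdot\nabla\Phi}\,dy$. Parametrize $\mathfrak m$ by the angle $\vartheta$ with $y=\sin\vartheta$ and $\vartheta=0$ at the origin. Then $d\rho$ is a smooth positive multiple of $\prod(1-y_i^2)^{-1/2}dy=d\vartheta_1d\vartheta_2$.
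\end{proof}

Let $\nu(\varphi)$ be the least eigenvalue of $-\Delta_\sA$ on symmetric functions.

\begin{lemma}[Resonance]\label{lm:res}
There is $Q_*>0$ such that $\nu(\varphi_{Q_*,0})=1$ and $\nu(\varphi_{Q,0})<1$ for all $Q>Q_*$. For $\varphi_*:=\varphi_{Q_*,0}$, this eigenvalue is simple among symmetric functions and has an eigenfunction $e_*$ with $e_*(0)=1$.
\end{lemma}

\begin{proof}
For $\varphi_{Q,0}$, the operator $\Delta_\sA$ is the sum of two copies of
\[
 v\longmapsto\frac{v''-Q\sin\vartheta\cos\vartheta\,v'}{1+Q\cos^2\vartheta}.
\]
The symmetries act by $\iota(\vartheta)=-\vartheta$ and $\mathfrak s_1(\vartheta)=(\vartheta_1+\pi,-\vartheta_2)$, and similarly for $\mathfrak s_2$. The symmetric functions therefore split into two invariant classes.

Functions of the first class are odd in each variable. Since $\sin\vartheta$ has eigenvalue $1$ and is positive on $(0,\pi)$, all eigenvalues in this class are at least $2$.

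Functions of the second class are even and $\pi$-antiperiodic in each variable. The least eigenvalue in this class is $2\nu_1(Q)$, where
\[
 \nu_1(Q)=\min_{v\in H_0^1(-\frac\pi2,\frac\pi2)}
 \frac{\int(v')^2e^{-\frac Q2\sin^2\vartheta}\,d\vartheta}
      {\int v^2(1+Q\cos^2\vartheta)e^{-\frac Q2\sin^2\vartheta}\,d\vartheta}.
\]
It is simple, and its eigenfunction does not vanish at $0$. The function $\nu_1$ is continuous and $\nu_1(0)=1$. The test function $\cos\vartheta$ shows that $\nu_1(Q)\to0$ as $Q\to\infty$. Let $Q_*$ be the largest solution of $\nu_1(Q)=\frac12$.
\end{proof}

From now on $\varphi$ is close to $\varphi_*$. Fix a smooth symmetric function $f_\sA$ on $\sA$ which vanishes near $P$ and satisfies $\int f_\sA e_*\,d\rho>0$. On symmetric functions consider the map
\begin{equation}\label{eq:aug}
 (V,\beta)\longmapsto\bigl((\Delta_\sA+1)V-\beta f_\sA,\ V(0)\bigr),\qquad\beta\in\RR .
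\end{equation}
It has index zero. At $\varphi_*$ it is injective: pairing with $e_*$ gives $\beta=0$, and then $V$ is a multiple of $e_*$ vanishing at $0$. It is therefore an isomorphism near $\varphi_*$, in H\"older and in Sobolev spaces. We obtain unique symmetric functions $E_\sA,G_\sA$ and numbers $\varepsilon,\gamma$ with
\begin{equation}\label{eq:EA}
\begin{aligned}
 (\Delta_\sA+1)E_\sA&=\varepsilon f_\sA\ \text{ on }\sA,& E_\sA&=1+O(|w|^2),\\
 (\Delta_\sA+1)G_\sA&=\gamma f_\sA\ \text{ on }\sA\setminus P,\qquad& G_\sA&=-\log|w|+O(|w|^{3/2}).
\end{aligned}
\end{equation}
For the second line, note that $(\Delta_\sA+1)\log|w|$ has only a logarithmic singularity off $w=0$. The correction to a cutoff of $-\log|w|$ thus lies in $C^{1,1/2}$, and it is even about $0$. Rescaled interior estimates bound its higher derivatives.

The numbers $\varepsilon$ and $\gamma$ depend continuously on $\varphi$ and smoothly on $(Q,\sigma)$. Pairing the first equation with the first symmetric eigenfunction shows that $\varepsilon$ has the sign of $1-\nu(\varphi)$. At $\varphi_*$, Green's identity shows that $\gamma\int f_\sA e_*\,d\rho$ is a positive multiple of $e_*(0)$. Hence $\gamma>0$ near $\varphi_*$.

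\subsection{Tuned potentials}

The number $\delta$ will determine the necks between copies of $\sT$, and $\varepsilon$ will determine the necks attached to $\sA$. The next condition makes their relative sizes comparable.

\begin{definition}[Tuning]
Suppose that $0<\delta<e^{-1}$ and $\varepsilon>0$. Define $\mu\in(0,e^{-1})$, $\ell$, and $\mathfrak d$ by
\[
 \ell=\log\frac1\mu,\qquad \mu\ell=\delta,\qquad \mathfrak d=\frac\gamma\varepsilon-\ell-a-1 .
\]
The potential is \emph{tuned} if $|\mathfrak d|<\frac12$.
\end{definition}

\begin{proposition}[Existence of tuned block potentials]\label{pr:tuned}
Every neighborhood of $\varphi_*$ contains a tuned block potential.
\end{proposition}

\begin{proof}
Tuning is an open condition. By Lemma~\ref{lm:approx}, it is enough to find tuned potentials $\varphi_{Q,\sigma}$ near $\varphi_*$. For small $\eta>0$, move along the segment from $(Q_*+\eta,0)$ to $(Q_*,\eta)$. By Lemma~\ref{lm:green}, $\delta/\sigma$ stays between two positive constants.

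At the initial point $\varepsilon>0$ by Lemma~\ref{lm:res}, so $\mathfrak d\to-\infty$ there. If $\varepsilon$ has a zero on the segment, then $\mathfrak d\to+\infty$ at the first one. Otherwise, at the final point we have $0<\varepsilon\leq C\eta$ and $\ell\leq C\log(1/\eta)$, so $\mathfrak d>0$. In both cases $\mathfrak d$ vanishes at a point where $\delta$ and $\varepsilon$ are positive.
\end{proof}

\section{Approximate Stacks}

In this section we join $\sA$ to $N$ copies of $\sT$ and estimate the error.

\begin{convention}
The potential $\varphi$ is tuned and close to $\varphi_*$. We fix $N\geq1$ and parameters
\[
 (\mu_0,\dots,\mu_{N-1})\in[\mu/2,2\mu]^N,
\]
and we set $\mu_N=0$, $m_0=1$, and $m_{j+1}=\mu_jm_j$ for $j<N$. The constants in $C$, $O(\cdot)$, and $\asymp$ are independent of $\varphi$, $N$, $j$, and the parameters. The symbol $o(1)$ refers to the limit $\varphi\to\varphi_*$ and is uniform in the other data. In this limit $\mu\to0$, while $|c|\asymp1$ and $\varepsilon\asymp\ell^{-1}$.
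\end{convention}

\subsection{Necks}

Let $o_j=0$ for odd $j$ and $o_j=q$ for even $j$. For $0\leq j\leq N-1$, neck $j$ is centered at $o_{j+1}$ and joins sheet $j$ to sheet $j+1$. Sheet $0$ lies over $\sA$, and the other sheets lie over $\sT$. Every construction at $o_{j+1}$ is transported by $\Gamma$ to the other three points of $o_{j+1}+P$.

Put $\alpha_0=\sqrt{\mu_0}$ and $\alpha_j=\sqrt{\mu_j/c}$ for $j\geq1$, using a fixed square root of $c$. Introduce coordinates $(Z,W,\tau)$ by
\begin{equation}\label{eq:scale}
 z=\alpha_jZ,\qquad w=\frac{m_{j+1}}{\alpha_j}W,\qquad t=m_{j+1}(\tau+t_j),
\end{equation}
where $t_j=a-\mu_{j+1}\delta-\log|\alpha_j|$. The contact condition $dt=\Re(w\,dz)$ becomes $d\tau=\Re(W\,dZ)$. It is satisfied by the following \emph{model necks}, parametrized by $s\in\CC^*$:
\begin{equation}\label{eq:neck}
 (Z,W,\tau)=
 \begin{cases}
  \bigl(-s^{-1},\ s,\ \log|s|\bigr),&j=0,\\
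  \bigl(s-s^{-1},\ s,\ \log|s|+\tfrac12\Re s^2\bigr),&j\geq1 .
 \end{cases}
\end{equation}
Their projections to the $(Z,W)$-plane are embedded holomorphic curves, so $\Im(dW\wedge dZ)$ vanishes on them. The stabilizer of $o_{j+1}$ acts by $s\mapsto-s$. The \emph{core} of the neck is the annulus $\{|Z|\leq3\}$ if $j\geq1$, and $\{|Z|,|W|\leq3\}$ if $j=0$.

The complement of the core consists of an upper end, where $|s|>1$, and a lower end, where $|s|<1$. For $j\geq1$, they are the graphs over $|Z|>3$ of
\begin{equation}\label{eq:ends}
 \tau_+=\tfrac12\Re Z^2+\log|Z|+1-\psi(Z),\qquad \tau_-=-\log|Z|+\psi(Z),
\end{equation}
where $\psi$ is even, harmonic, and $O(|Z|^{-2})$. Indeed, the roots $s_\pm$ of $s-s^{-1}=Z$ satisfy $s_-=-Z^{-1}(1+O(Z^{-2}))$, $s_+s_-=-1$, and $s_+^2+s_-^2=Z^2+2$. For $j=0$, the lower end is the graph of $-\log|Z|$. The upper end is a graph over the $W$-plane, generated by $\tau-\Re(WZ)=\log|W|+1$.

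\subsection{Sheets and matching}

Fix a small radius $\bar r>0$ and a cutoff function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $E$ be the symmetric function on $\sT$ which is supported near $P$ and equals $\chi(|z|/\bar r)J_0(|z|)$ near $0$. Here $J_0$ is the Bessel function. Then $f=(\Delta+1)E$ is supported in the annuli $\bar r\leq|z|\leq2\bar r$. Denote by $G_j,E_j,f_j$ the translates of $G,E,f$ by $o_j$. Green's identity and the disjointness of the supports give
\begin{equation}\label{eq:pair}
 \int_\sT G_jf_j\,dA_z=-8\pi,\qquad\int_\sT E_{j+1}f_j\,dA_z=0 .
\end{equation}

Define
\begin{align*}
 U_0&=m_1\bigl(-G_\sA+(t_0+1-\log\alpha_0)E_\sA\bigr),\\
 U_j&=m_j\bigl(G_j-\mu_jG_{j+1}+b_jE_{j+1}\bigr)\quad(1\leq j<N),\qquad U_N=m_NG_N,
\end{align*}
where $b_j=\mu_j(t_j+a+1-\log|\alpha_j|)-\delta$. Away from the poles,
\[
 (\Delta_\sA+1)U_0=b_0f_\sA,\qquad(\Delta+1)U_j=m_jb_jf_{j+1},\qquad(\Delta+1)U_N=0,
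\]
and the first identity defines $b_0$. The definitions of $t_j$, $\mu$, and $\mathfrak d$ give
\begin{equation}\label{eq:b}
 b_0=\varepsilon\mu_0\Bigl(\log\frac\mu{\mu_0}-\mathfrak d-\mu_1\delta\Bigr),\qquad
 b_j=(\mu_j-\mu)\ell+O(\mu)\quad(1\leq j<N).
\end{equation}

The constants were chosen so that these functions match the ends of the necks. By \eqref{eq:G} and \eqref{eq:EA}, near the center of neck $j$ we have
\begin{equation}\label{eq:match}
\begin{aligned}
 U_{j+1}&=m_{j+1}(-\log|Z|+t_j)+m_{j+1}O(|z|^{3/2}),\\
 U_j&=m_{j+1}\bigl(\tfrac12\Re Z^2+\log|Z|+1+t_j\bigr)\\
    &\qquad+m_jO\bigl(|z|^4+\mu\ell|z|^2+\mu|z|^{3/2}\bigr)&&(j\geq1),\\
 U_0&=m_1(\log|W|+1+t_0)+m_1O\bigl(|w|^{3/2}+\ell|w|^2\bigr)&&(j=0).
\end{aligned}
\end{equation}
In each line let $U^{\mathrm{rem}}$ denote the $O$-term. On any fixed annulus in $Z$, or in $W$ for $U_0$, it is $m_{j+1}O(\mu^{3/4})$.

Near neck $j$, replace each of the two adjacent functions $U$ by
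\begin{equation}\label{eq:patch}
 U-\chi(|Z|/4)\,U^{\mathrm{rem}}\pm m_{j+1}\chi(|z|/\bar r)\,\psi(Z).
\end{equation}
The sign is $+$ for $U_{j+1}$ and $-$ for $U_j$. For $j=0$ the last term is omitted, and for $U_0$ we use $W$ in place of $Z$. Call the modified functions $\widehat U_j$.

The \emph{sheet} $\mathcal S_j$ is the graph of $\widehat U_j$ over the complement of the discs $|Z|<3$ of the adjacent necks, or of the discs $|W|<3$ if $j=0$. By \eqref{eq:ends} and \eqref{eq:match}, it coincides with the model necks on the collars of radii between $3$ and $4$. The sheets and cores therefore form a closed connected $\Gamma$-invariant immersed Lagrangian surface $\widehat\Sigma$. It consists of $N+1$ tori joined by $4N$ necks, so
\begin{equation}\label{eq:euler}
 \chi(\widehat\Sigma)=-8N .
\end{equation}

\subsection{Weighted norms and the perturbation operator}

On $\mathcal S_j$ with $j\geq1$, let $r_+$ and $r_-$ be regularized distances to $o_j+P$ and $o_{j+1}+P$. Each equals the distance up to $2\bar r$ and equals $1$ beyond $3\bar r$. On $\mathcal S_N$ we take $r_-\equiv1$. Put $r=r_+r_-$. On $\mathcal S_0$, let $r$ be a positive function that equals $|w|$ near $P$ and is comparable to $1$ elsewhere.

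Give $\widehat\Sigma$ the metric $r^{-2}|dz|^2$ on $\mathcal S_j$ for $j\geq1$. On $\mathcal S_0$ use $r^{-2}g_\sA$, where $g_\sA$ is a smooth metric on $\sA$ equal to $|dw|^2$ near $P$. Extend the metric over the cores conformally in $s$, with uniformly bounded geometry. Define the weight
\[
 \varpi=
 \begin{cases}
  \mu^{1/4}r^{1/2}&\text{on }\mathcal S_0,\\
  m_j\,r_-/r_+&\text{on }\mathcal S_j,\ j\geq1,\\
  m_j\sqrt\mu&\text{on the cores of neck }j .
 \end{cases}
\]
The definitions are comparable where the regions meet. All choices are $\Gamma$-invariant and depend continuously on the data. Put
\[
 \|v\|_k=\sup_{o\in\widehat\Sigma}\ \varpi(o)^{-1}\|v\|_{C^{k,1/2}(B_1(o))}.
\]

A small symmetric function $v$ determines a Lagrangian immersion $F_v:\widehat\Sigma\to X$, together with local primitives $t$, as follows. On $\mathcal S_j$ it is the graph of $\widehat U_j+v$. On each of the two model cores, fix an even field of transverse Lagrangian planes. We require it to equal $\{dZ=0\}$ on the collars that are graphs over $Z$, and $\{dW=0\}$ on the collar that is a graph over $W$. Such a field exists because the Lagrangian complements of a Lagrangian plane form an affine space.

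The corresponding affine planes foliate a neighborhood of the core. By Weinstein's theorem \cite[Theorem~7.1]{We}, there is a unique germ of symplectomorphism onto the cotangent bundle which fixes the core and takes the leaves to the fibers. In this chart, and in the coordinates \eqref{eq:scale}, let $F_v$ be the $1$-jet graph of $v/m_{j+1}$. By uniqueness, the definitions agree on the collars.

Set
\[
 \cF(v)=r^2\cP_\sA(\widehat U_0+v)\ \text{ on }\mathcal S_0,\qquad
 \cF(v)=r^2\cP_\sT(\widehat U_j+v)\ \text{ on }\mathcal S_j,\ j\geq1 .
\]
On the collars, $\cF(v)$ is $F_v^*\Psi$ divided by an area form which is positive for the complex orientation of $s$. We extend this area form over the core with uniform bounds, and define $\cF(v)$ there by the same quotient. Then $\cF$ preserves symmetric functions, and $F_v$ is a profile if $\cF(v)=0$.

Finally, let $\bff_0=r^2f_\sA$ on $\mathcal S_0$ and $\bff_j=m_jr^2f_{j+1}$ on $\mathcal S_j$ for $1\leq j<N$, extended by zero. Write $b\cdot\bff=\sum_{j=0}^{N-1}b_j\bff_j$.

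\begin{proposition}[Error and remainder estimates]\label{pr:error}
Let $\cL=D\cF(0)$.
\begin{enumerate}
\item[(i)] $\|\cF(0)-b\cdot\bff\|_0\leq C\mu$.
\item[(ii)] Up to operators whose coefficients are $o(1)$ in $C^{0,1/2}$, the operator $\cL$ equals $r^2(\Delta_\sA+1)$ on $\mathcal S_0$, equals $r^2(\Delta+1)$ on the other sheets, and equals a uniformly positive and bounded multiple of $\partial_s\partial_{\bar s}$ on the cores.
\item[(iii)] For each fixed $K$, if $\|v\|_2\leq K\mu$, then $\|(D\cF(v)-\cL)u\|_0\leq o(1)\|u\|_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We give the pointwise bounds. The same bounds hold for the scale-invariant H\"older norms. Throughout, $\|v\|_2\leq K\mu$.

\emph{Cores.} Here $|z|,|w|\leq C\sqrt\mu$ and $|t|\leq Cm_{j+1}\ell$. Substituting \eqref{eq:scale} into \eqref{eq:Psi} gives
\[
 m_{j+1}^{-1}\Psi=\Im(dW\wedge dZ)+O(\mu\ell),
\]
with all derivatives, on bounded sets of $(Z,W,\tau)$. Since $m_{j+1}\asymp\sqrt\mu\,\varpi$, we get $|\cF(0)|\leq C\mu^{3/2}\ell\,\varpi$. The linearization of $\Im(dW\wedge dZ)$ at the model neck is the conformally invariant Laplacian $d{*}d$. This is clear where the neck is a graph over $Z$, and so holds everywhere by continuity. Finally, $v/m_{j+1}=O(K\sqrt\mu)$. This proves (i)--(iii) on the cores.

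\emph{Nonlinear terms on $\mathcal S_j$, $j\geq1$.} Put $\Lambda=r\varpi=m_jr_-^2$. Since $m_j\leq2\mu$ and $r_\pm\geq\sqrt\mu/C$, we have $\Lambda\leq C\mu$ and $\Lambda/r\leq C\sqrt\mu$. Also $\mu\varpi\leq C\sqrt\mu\,\Lambda$. So $U=\widehat U_j+v$ satisfies
\begin{equation}\label{eq:Ubound}
 |U|\leq C\ell\Lambda,\qquad r|DU|+r^2|D^2U|\leq C\Lambda .
\end{equation}
By \eqref{eq:PT}, the difference $\cP_\sT(U)-(\Delta+1)U$ is a sum of terms of the types
\[
 U^3,\qquad U^2D^2U,\qquad(DU)^2D^2U,\qquad U(D^2U)^2,
\]
with coefficients that are smooth functions of $(U,DU)$. After multiplication by $r^2$, it is bounded by $C\ell^3\Lambda^3/r^2\leq C\ell^3\mu^{3/2}\varpi$. The coefficients of its linearization are bounded by $C\ell^2\Lambda^2/r^2\leq C\ell^2\mu$.

\emph{Nonlinear terms on $\mathcal S_0$.} The function $V=\widehat U_0+v$ satisfies $|V|+r|DV|+r^2|D^2V|\leq C\mu\ell$. By \eqref{eq:PA}, the nonlinear terms near $P$ have the types $t^3$, $t^2D^2V$, and $t(D^2V)^2$. Away from $P$ they are at least quadratic in the $2$-jet of $V$. After multiplication by $r^2$, they are bounded by $C\mu^2\ell^3\leq C\mu^{3/2}\ell^3\varpi$. The coefficients of their linearization are bounded by $C\mu\ell^2$. This completes the proof of (ii) and (iii).

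\emph{Linear terms.} The functions $U_j$ contribute exactly $b\cdot\bff$, so only the two modifications in \eqref{eq:patch} remain. The first is supported where $\varpi\asymp m_{j+1}/\sqrt\mu$, and it contributes $m_{j+1}O(\mu^{3/4})=O(\mu^{5/4})\varpi$. For the second, recall that $\psi$ is harmonic and $\psi=O(\mu/|z|^2)$. Hence $r^2(\Delta+1)(m_{j+1}\chi\psi)=O(\mu m_{j+1})$. Since $m_{j+1}\leq C\varpi$ on its support, (i) follows.
\end{proof}

\section{Uniform Linear Theory and Global Closing}

We first solve the equation modulo the $N$ functions $\bff_j$. We then remove these functions by varying the $N$ parameters.

\subsection{The linear estimate}

Let $\mathcal V$ be the space of symmetric functions $v\in C^{2,1/2}(\widehat\Sigma)$ such that
\begin{equation}\label{eq:constraint}
 \int_{\mathcal S_j}vf_j\,dA_z=0,\qquad1\leq j\leq N .
\end{equation}
For $\beta\in\RR^N$ put $|\beta|=\max\{\mu^{-1/4}|\beta_0|,|\beta_1|,\dots,|\beta_{N-1}|\}$. Then $\|\beta\cdot\bff\|_0\leq C|\beta|$.

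\begin{proposition}[Invertibility independent of the height]\label{pr:linear}
There are a neighborhood of $\varphi_*$ and a constant $C$ with the following property. For every tuned $\varphi$ in this neighborhood, every $N$, and all parameters, the map $(v,\beta)\mapsto\cL v-\beta\cdot\bff$ is an isomorphism from $\mathcal V\times\RR^N$ onto the symmetric functions of class $C^{0,1/2}$, and
\[
 \|v\|_2+|\beta|\leq C\|\cL v-\beta\cdot\bff\|_0 .
\]
\end{proposition}

\begin{proof}
The operator $\cL$ is homotopic to the Laplacian through $\Gamma$-invariant elliptic operators, so it has index zero on symmetric functions. Adding $N$ unknowns and $N$ constraints does not change the index. It is therefore enough to prove the estimate.

Suppose that it fails along a sequence of tuned potentials $\varphi\to\varphi_*$, with arbitrary heights $N$ and parameters. We suppress the sequence index. By the local Schauder estimates we may assume that
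\[
 \sup\frac{|v|}\varpi+|\beta|=1,\qquad\|v\|_2\leq C,\qquad\|\cL v-\beta\cdot\bff\|_0\to0 .
\]

\emph{Step 1: limits on $\sT$.} Choose any sequence of indices $j\geq1$. After passing to a subsequence, the parity of $j$ is fixed, and either $j<N$ throughout or $j=N$ throughout. In the first case, $(v/m_j,\beta_j)$ subconverges to a pair $(v_\infty,\beta_\infty)$, where $v_\infty$ is symmetric and
\[
 (\Delta+1)v_\infty=\beta_\infty f_{j+1},\qquad|v_\infty|\leq r_-/r_+
\]
away from $P\cup(q+P)$. The singularity at $o_{j+1}$ is removable, and $v_\infty(o_{j+1})=0$. At $o_j$ the function is even and bounded by $|z|^{-1}$, so its singularity is at most logarithmic. Since $\Delta+1$ is injective on symmetric functions,
\[
 v_\infty=\kappa G_j+\beta_\infty E_{j+1}\qquad\text{for some }\kappa\in\RR .
\]
Now \eqref{eq:constraint} and \eqref{eq:pair} give $\kappa=0$, and evaluation at $o_{j+1}$ gives $\beta_\infty=0$. In the second case $v_\infty=\kappa G_j$, and again $\kappa=0$.

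\emph{Step 2: the limit on $\sA$.} The pair $\mu^{-1/4}(v,\beta_0)$ subconverges to a symmetric solution of $(\Delta_\sA+1)v_\infty=\beta_\infty f_\sA$ on $\sA\setminus P$ with $|v_\infty|\leq r^{1/2}$. The singularities are removable and $v_\infty(0)=0$. The limit vanishes because \eqref{eq:aug} is injective.

\emph{Step 3: limits on the necks.} The indices in Step 1 were arbitrary. Hence $|\beta|\to0$, and $v/\varpi\to0$ uniformly on the parts of all sheets where $r$ exceeds any fixed positive number. Choose points at which $|v|\geq\varpi/2$. They lie in the cores or satisfy $r\to0$.

Up to $\Gamma$, each such point lies in the annulus formed by a core and the adjacent parts $\{r\leq\bar r\}$ of its two sheets. Through \eqref{eq:neck}, $s$ is a conformal coordinate on this annulus, and the metric is comparable to $|ds/s|^2$. The weight is comparable to $m_j\sqrt\mu\,|s|$ if $j\geq1$, and to $\sqrt\mu\min\{|s|,|s|^{1/2}\}$ if $j=0$.

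Divide $s$ by its value at the chosen point, and divide $v$ by the value of $\varpi$ there. The annuli then exhaust $\CC^*$, and $r\to0$ on compact subsets. By Proposition~\ref{pr:error}(ii), we obtain in the limit a nonzero even harmonic function on $\CC^*$ bounded by $C(|s|^{1/2}+|s|)$. It extends across $0$ with value zero, and it is linear by Liouville's theorem. Being even, it vanishes. This is a contradiction.
\end{proof}

\subsection{Closing the stack}

\begin{theorem}[Exact stacks]\label{th:exact}
If $\varphi$ is tuned and sufficiently close to $\varphi_*$, then for every $N\geq1$ there are parameters $\mu_j\in[\mu/2,2\mu]$ and a smooth symmetric function $v$ such that $\cF(v)=0$ and $\|v\|_2\leq C\mu$.
\end{theorem}

\begin{proof}
For given parameters, write the equation $\cF(v)=(b+\beta)\cdot\bff$ as
\[
 \cL v-\beta\cdot\bff=-\bigl(\cF(0)-b\cdot\bff\bigr)-\bigl(\cF(v)-\cF(0)-\cL v\bigr).
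\]
By Propositions~\ref{pr:error} and~\ref{pr:linear}, there is a fixed $K$ such that the associated map on $\mathcal V\times\RR^N$ contracts the ball $\|v\|_2+|\beta|\leq K\mu$ into its interior. The required closeness of $\varphi$ to $\varphi_*$ does not depend on $N$. We obtain a unique solution in this ball, and it satisfies
\[
 |\beta_0|\leq K\mu^{5/4},\qquad|\beta_j|\leq K\mu\quad(j\geq1).
\]
For fixed $\varphi$ and $N$, the surfaces $\widehat\Sigma$ form a smooth family. Uniqueness and the implicit function theorem show that $\beta$ depends continuously on the parameters.

By \eqref{eq:b} and $\varepsilon\asymp\ell^{-1}$,
\[
 \frac{b_0+\beta_0}{\varepsilon\mu_0}=\log\frac\mu{\mu_0}-\mathfrak d+o(1),\qquad
 \frac{b_j+\beta_j}{\mu\ell}=\frac{\mu_j}\mu-1+o(1)\quad(j\geq1).
\]
Since $|\mathfrak d|<\frac12<\log2$, each function $b_j+\beta_j$ has opposite signs on the faces $\mu_j=\mu/2$ and $\mu_j=2\mu$ of the parameter cube. The Poincar\'e--Miranda theorem gives a point where they all vanish. There $\cF(v)=0$, and $v$ is smooth by elliptic regularity.
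\end{proof}

\section{Embeddedness, Topology, and Hamiltonian Index}

The sheets accumulate on $\sT$ as $N$ grows. We show that they are separated by the size of $w$, and then pass to projective space.

\subsection{Separation of the sheets}

\begin{proposition}[Embeddedness]\label{pr:emb}
If $\varphi$ is sufficiently close to $\varphi_*$, the immersion $F_v$ of Theorem~\ref{th:exact} is an embedding for every $N$.
\end{proposition}

\begin{proof}
Regard $|w|=|B^{1/2}y|$ as a function on $X$. We claim that along $F_v$,
\begin{equation}\label{eq:w}
\begin{aligned}
 &|w|\asymp r\ \text{ on }\mathcal S_0,&\qquad&|w|\asymp m_j\,r_-/r_+\ \text{ on }\mathcal S_j,\ 1\leq j<N,\\
 &|w|\leq Cm_N/r_+\ \text{ on }\mathcal S_N,&&|w|\asymp m_j\sqrt\mu\ \text{ on the cores of neck }j .
\end{aligned}
\end{equation}
On $\mathcal S_0$ this holds because $w$ is the base coordinate near $P$. On the cores it holds because $W=s+o(1)$ and $|s|\asymp1$.

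On $\mathcal S_j$ with $j\geq1$, we have $|w|=|D(\widehat U_j+v)|$ and $|Dv|\leq C\mu\varpi/r\leq C\sqrt\mu\,\varpi$. So it is enough to consider $\widehat U_j$. On the model ends, $|W|\asymp|Z|$ or $|W|\asymp|Z|^{-1}$, which gives the stated sizes. By \eqref{eq:match}, the remainders change the gradient by a relative amount $O(|z|^{3/2})+o(1)$. This proves the claim on small discs of fixed radius around the necks. Outside these discs, $\widehat U_j/m_j-G_j=o(1)$ in $C^1$. For $j<N$, the function $G_j$ has no critical point there, by Lemma~\ref{lm:green} and continuity in $\varphi$. This proves \eqref{eq:w}.

Put $\lambda_j=m_j\sqrt\mu$, so that $\lambda_{j+1}\leq2\mu\lambda_j$. By \eqref{eq:w}, for $0\leq j<N$ we have
\[
 |w|\geq\lambda_j/C\ \text{ on }\mathcal S_j,\qquad
 |w|\asymp\lambda_j\ \text{ on the cores of neck }j,\qquad
 |w|\leq C\lambda_j\ \text{ on }\mathcal S_{j+1}.
\]
Each sheet is a graph and is therefore embedded. Suppose that two distinct points have the same image. The last bounds show that, for some $j$, both points lie in the union of $\mathcal S_j$, $\mathcal S_{j+1}$, and the cores of neck $j$, and that $|w|\leq C\lambda_j$ at their image.

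One of the points lies in a core or in $\mathcal S_j$. In the latter case, \eqref{eq:w} places it within distance $C\sqrt\mu$ of the center of a neck of level $j$. Thus, up to $\Gamma$, the common image has $|Z|,|W|\leq C$ in the coordinates \eqref{eq:scale}. Both points then lie in a fixed annulus $R^{-1}\leq|s|\leq R$ of the same neck. On this annulus the $(Z,W)$-components of $F_v$ differ from the embedding \eqref{eq:neck} by $o(1)$ in $C^1$. Hence $F_v$ is injective there, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition~\ref{pr:tuned}, we can choose a tuned block potential to which Theorem~\ref{th:exact} and Proposition~\ref{pr:emb} apply. Let $\Sigma_N=F_v(\widehat\Sigma)$. Its Euler characteristic is given by \eqref{eq:euler}.
\end{proof}

\subsection{The projective examples}

We normalize $\CP^n$ to have holomorphic sectional curvature $4$. By Oh's second variation formula \cite{Oh90}, the Hamiltonian index of a closed connected minimal Lagrangian is the number of Laplace eigenvalues in $(0,2(n+1))$, counted with multiplicity.

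\begin{proof}[Proof of Theorem C]
Points of a surface have zero capacity. So there is a smooth function $u$ on $\sT$, vanishing near $P\cup(q+P)$, such that
\begin{equation}\label{eq:test}
 \int_\sT|Du|^2\,dA_z<\int_\sT u^2\,dA_z
\end{equation}
for all potentials near $\varphi_*$. Choose the block potential in Theorem B so close to $\varphi_*$ that \eqref{eq:test} holds and the support of $u$ avoids the discs removed from the sheets. This potential is now fixed, and constants may depend on it and on $n$.

Put $n_0=4p+3$. Given $n\geq n_0$, take $d_0=n-n_0$ and $L_N=L_{\Sigma_N}$. By Theorem A, $L_N$ is a closed connected embedded minimal Lagrangian in $\CP^n$. The fibers of $L_N\to\Sigma_N$ are connected, so this map is surjective on fundamental groups. Hence
\[
 b_1(L_N)\geq b_1(\Sigma_N)\geq1-\chi(\Sigma_N)=8N+1 .
\]

The manifold $L_N$ is the restriction to $\Sigma_N$ of a fixed compact fiber bundle over $X$. Its volume is therefore comparable to the area of $\Sigma_N$. By \eqref{eq:Ubound}, each $\mathcal S_j$ with $j\geq1$ is a graph of bounded slope over most of $\sT$. The cores and $\mathcal S_0$ have bounded area. Thus $\Vol(L_N)\asymp N$.

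The manifold $M_\sT$ has the metric $\sum p_k(d\theta_k^2+g_{Y_k})$. On it,
\[
 \langle dx_i,dx_l\rangle=\sum_k\frac{(\ba_k)_i(\ba_k)_l}{p_k}=2B_{il},
\]
and $x$ pushes the volume forward to a multiple of $dA_z$. By \eqref{eq:test}, the function $u(x)$ has Rayleigh quotient less than $2$ on $M_\sT$. The ambient sphere has radius $\sqrt{n+1}$, so the quotient on $L_\sT$ is less than $2(n+1)$.

Over the support of $u$, sheet $j$ is the graph of a function of $C^2$ norm $O((2\mu)^j)$. Hence there is $j_0$, independent of $N$, such that for $j_0<j\leq N$ the same strict inequality holds on the part of $L_N$ over sheet $j$. These test functions have disjoint supports. So $L_N$ has at least $N-j_0$ eigenvalues below $2(n+1)$, and exactly one of them is zero.
\end{proof}

\begin{proof}[Proof of Theorem D]
By \eqref{eq:shrinker}, $M_{\Sigma_N}$ is a closed embedded Lagrangian self-shrinker. It lies in a fixed sphere, so its Gaussian area is a fixed multiple of $\Vol(L_N)$. This area is a lower bound for the entropy. As above, $b_1(M_{\Sigma_N})\geq8N+1$.

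By \cite[Proposition~6.1]{LZ}, a closed connected embedded minimal Lagrangian in $\CP^n$ has a finite connected cover whose horizontal lift is, after a phase rotation, an embedded phase-saturated special Legendrian. Apply this to $L_N$. Passing to a finite cover decreases neither the volume nor the first Betti number.
\end{proof}

\begin{remark}[Orientability]\label{rm:orient}
An oriented embedded Lagrangian surface in $X$ has homology class $(k,-k)$ for some $k$, and hence Euler characteristic $2k^2\geq0$. So $\Sigma_N$ is nonorientable. The bundle $L_N\to\Sigma_N$ has connected structure group, so $L_N$ is nonorientable as well. We do not know whether the orientable embedded minimal Lagrangians of a fixed $\CP^n$, $n\geq3$, have bounded volume.
\end{remark}

\appendix

\section{The Green Function of the Central Torus}\label{ap:green}

\begin{proof}[Proof of Lemma~\ref{lm:green}]
For $\varphi_{Q,\sigma}$, the matrix $B$ has diagonal entries $\kappa=1+Q$ and off-diagonal entries $\sigma$. Fourier expansion gives, away from $P$,
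\begin{equation}\label{eq:heat}
 G(x)=C_B\int_0^\infty e^u\sum_{k_1,k_2\ \mathrm{odd}}e^{-u\,k\cdot Bk}e^{ik\cdot x}\,du,
\end{equation}
where $C_B>0$ depends smoothly on $B$. The integrand and its derivatives in $x$ and $B$ decay exponentially as $u\to\infty$, because $k\cdot Bk\geq2$. By Poisson summation, they tend to zero rapidly as $u\to0$, locally uniformly off $P$. We may therefore differentiate under the integral.

For $\sigma=0$, the sum in \eqref{eq:heat} is $\theta(\kappa u,x_1)\theta(\kappa u,x_2)$. By Jacobi's triple product,
\begin{align*}
 \theta(u,x)&:=\sum_{k\ \mathrm{odd}}e^{-uk^2}e^{ikx}\\
 &=2e^{-u}\cos x\prod_{m\geq1}(1-e^{-8mu})\bigl(1+2e^{-8mu}\cos2x+e^{-16mu}\bigr).
\end{align*}
The infinite product is positive and nonincreasing on $[0,\frac\pi2]$. Hence $\theta>0$ on $[0,\frac\pi2)$, $\theta(u,\frac\pi2)=0$, and $\partial_x\theta<0$ on $(0,\frac\pi2]$. In particular $\delta=G(q)=0$.

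In the square $|x_1|,|x_2|\leq\frac\pi2$, it follows that $\partial_1G\neq0$ when $x_1\neq0$ and $|x_2|<\frac\pi2$. Likewise $\partial_2G\neq0$ when $x_2\neq0$ and $|x_1|<\frac\pi2$. Only the pole and the corners remain, and the corners are critical by symmetry. The translates of the square by $P$ cover $\sT$, so the critical set is $q+P$. Moreover,
\[
 \partial_1\partial_2G(q)=C_B\int_0^\infty e^u\,\partial_x\theta(\kappa u,\tfrac\pi2)^2\,du>0,
\]
which gives $c\neq0$.

Finally, $\partial_\sigma$ acts on the sum in \eqref{eq:heat} as $2u\,\partial_1\partial_2$. The derivative of $C_B$ does not contribute at $q$, since $G(q)=0$. Therefore
\[
 \partial_\sigma\delta\big|_{\sigma=0}=2C_B\int_0^\infty u\,e^u\,\partial_x\theta(\kappa u,\tfrac\pi2)^2\,du>0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S. Aryan and A. D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

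\bibitem{BG} L. Bedulli and A. Gori, \emph{Homogeneous Lagrangian submanifolds}, Comm. Anal. Geom. \textbf{16} (2008), 591--615.

\bibitem{CM} E. Carberry and I. McIntosh, \emph{Minimal Lagrangian $2$-tori in $\CP^2$ come in real families of every dimension}, J. London Math. Soc. \textbf{69} (2004), 531--544.

\bibitem{CLU} I. Castro, H. Li, and F. Urbano, \emph{Hamiltonian-minimal Lagrangian submanifolds in complex space forms}, Pacific J. Math. \textbf{227} (2006), 43--63.

\bibitem{CT} H. Chen and M. Traizet, \emph{Stacking disorder in periodic minimal surfaces}, arXiv:1908.06276.

\bibitem{Dong} Y. Dong, \emph{Hamiltonian-minimal Lagrangian submanifolds in Kaehler manifolds with symmetries}, Nonlinear Anal. \textbf{67} (2007), 865--882.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{HK} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007), 223--294.

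\bibitem{HOP} S. Heller, C. Ouyang, and F. Pedit, \emph{Embedded special Legendrian surfaces in $\Sph^5$}, arXiv:2604.21521.

\bibitem{HsL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. \textbf{5} (1971), 1--38.

\bibitem{Kaj} T. Kajigaya, \emph{Reductions of minimal Lagrangian submanifolds with symmetries}, arXiv:1710.05535.

\bibitem{Kap} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem{Lawlor} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989), 437--446.

\bibitem{Lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

\bibitem{Lee} Y.-I. Lee, \emph{Embedded special Lagrangian submanifolds in Calabi--Yau manifolds}, Comm. Anal. Geom. \textbf{11} (2003), 391--423.

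\bibitem{LZ} H. Li and Y. Zhang, \emph{The geometry and dynamics of spiral minimal products}, arXiv:2608.02370.

\bibitem{LMY} Y. Luo, H. Ma, and J. Yin, \emph{Uniqueness of embedded minimal Lagrangian tori in $\CP^2$}, arXiv:2609.18749.

\bibitem{MP} A. Mironov and T. Panov, \emph{Intersections of quadrics, moment-angle manifolds, and Hamiltonian-minimal Lagrangian embeddings}, arXiv:1103.4970.

\bibitem{NT} H. Naitoh and M. Takeuchi, \emph{Totally real submanifolds and symmetric bounded domains}, Osaka J. Math. \textbf{19} (1982), 717--731.

\bibitem{Og} V. Oganesyan, \emph{Non-isotopic monotone Lagrangian submanifolds of $\CC^n$}, arXiv:1911.11407.

\bibitem{Oh90} Y.-G. Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. \textbf{101} (1990), 501--519.

\bibitem{Oh94} Y.-G. Oh, \emph{Mean curvature vector and symplectic topology of Lagrangian submanifolds in Einstein--K\"ahler manifolds}, Math. Z. \textbf{216} (1994), 471--482.

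\bibitem{We} A. Weinstein, \emph{Symplectic manifolds and their Lagrangian submanifolds}, Adv. Math. \textbf{6} (1971), 329--346.

\bibitem{Wiygul} D. Wiygul, \emph{Minimal surfaces in the $3$-sphere by stacking Clifford tori}, arXiv:1502.07420.

\bibitem{Zhang} Y. Zhang, \emph{Minimal products via weighted spheres}, arXiv:2609.24886.

\end{thebibliography}

\end{document}
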